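# Real polynomial singularities with rich topology: uniform constants and sharp constructions on every real variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lerario and Stecconi proved probabilistically that every intrinsic singularity type $W$ of codimension between $1$ and $n$ occurs, for polynomial maps of large degree $d$ on $S^n$, with total Betti number at least $c(W)d^n$. Their constant is not explicit. We construct at least $\lfloor d/(r+2)\rfloor^n$ components in every degree, where $r$ is the order of the jets, with no other dependence on $W$. We prove that on $\mathbb R^n$ the optimal Betti numbers have an asymptotic constant, and that this constant, multiplied by the degree of the variety, can be achieved on every real affine variety with a smooth real point. The same method shows that every smooth real projective variety with a real point contains asymptotically maximal hypersurfaces and complete intersections.

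## 1. Introduction

Homology has coefficients in $\mathbb Z/2$, and $b=\sum_i b_i$. Let $P_d$ be the space of real polynomials of degree at most $d$ on $\mathbb R^n$. Let $H_d$ be the space of forms of degree $d$ in $n+1$ variables, viewed as functions on $S^n$.

Let $J$ be the space of $r$-jets at $0$ of maps $\mathbb R^n\to\mathbb R^k$. Throughout, $W\subset J$ is semialgebraic and invariant under germs of diffeomorphisms of $(\mathbb R^n,0)$. These are the fibres of the *intrinsic* sets of [LS1]. For a smooth map $p$ from an $n$-manifold $M$ to $\mathbb R^k$, let $\Sigma(p)\subset M$ be the set where the $r$-jet of $p$ lies in $W$.

Fix $I\subset\{0,\dots,n\}$ and put $b_I=\sum_{i\in I}b_i$. For a finite-dimensional space $V$ of smooth functions on $M$, define
$$\beta(V)=\sup\{t:\ b_I(\Sigma(p))\ge t\text{ for all $p$ in some nonempty open subset of }V^k\}.$$

### Previous results

For the total Betti number, $\beta(H_d)=O(d^n)$ by [LS2]. The main theorem of [LS1] states that, if $1\le\operatorname{codim}W\le n$, then $\beta(H_d)\ge c(W)d^n$ for $d\ge d(W)$. Neither $c(W)>0$ nor $d(W)$ is explicit. To my knowledge this is the best previous result for general $W$.

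More is known for zero sets and critical points.

- Families that are asymptotically maximal for the Smith–Thom inequality $b(Z(\mathbb R))\le b(Z(\mathbb C))$ exist in projective spaces (Itenberg–Viro [IV]), in toric varieties (Bertrand [Be], including complete intersections), and in surfaces (Gayet–Welschinger [GW1]).
- For hypersurfaces of projective space, Bihan [Bi] proved that the maximal individual Betti numbers have asymptotic constants. See Arnal [Ar] for lower bounds on them.
- On an arbitrary smooth projective variety with a real point, Ancona [A1] obtained zero sets with Betti numbers at least $cd^n$, for a non-explicit $c>0$. The existence of asymptotically maximal hypersurfaces is stated as open in [A1, §1.1] and [LS1, §3.1]. Ancona also asks whether growth of order $d^n$ holds for big divisors.
- Kozhasov [K] determined the maximal number of critical points of a generic form on the sphere.

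### New results

Put $\nu_d=2$ for even $d$ and $\nu_d=1$ for odd $d$.

**Theorem A.** *Suppose $1\le\operatorname{codim}W\le n$. For every $d$ there is a nonempty open set of $p\in H_d^k$ with*
$$b_0(\Sigma(p))\ \ge\ \nu_d\left\lfloor\frac d{r+2}\right\rfloor^n .$$

By an *affine variety* we mean an irreducible $X\subset\mathbb C^N$ of dimension $n$, defined over $\mathbb R$, whose manifold $M$ of smooth real points is nonempty. Let $V_d(X)$ consist of the restrictions to $M$ of real polynomials of degree at most $d$.

**Theorem B.** *For every $W$ and $I$ the following hold.*

1. *The limit $\gamma=\gamma(W,I)=\lim_{d\to\infty}\beta(P_d)/d^n$ exists and is finite. If $0\in I$ and $1\le\operatorname{codim}W\le n$, then $\gamma\ge(r+2)^{-n}$.*
2. *On the sphere, $\beta(H_d)\ge(\nu_d\gamma-o(1))\,d^n$.*
3. *On every affine variety $X$, $\ \beta(V_d(X))\ge(\gamma\deg X-o(1))\,d^n$.*

Equality holds in (3) for affine space. So $\gamma$ is the best constant valid for all varieties. For zero sets and critical points we obtain the exact leading term on each variety.

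**Theorem C.** *In (1) and (2), let $X$ be a smooth, geometrically irreducible real projective variety of dimension $n$ with $X(\mathbb R)\neq\emptyset$, and let $L$ be a real line bundle on $X$.*

1. *Let $L$ be ample and $1\le k\le n$. For all large $d$ there is a smooth complete intersection $Z_d$ of $k$ real divisors in $|dL|$ with*
$$b(Z_d(\mathbb R))=\binom{n-1}{k-1}(L^n)\,d^n+O(d^{n-1}\log d).$$
*In particular $b(Z_d(\mathbb R))/b(Z_d(\mathbb C))\to1$.*
2. *If $L$ is big and $0\le i<n$, then $\limsup_d d^{-n}\max_{Z\in|dL|}b_i(Z(\mathbb R))\ge\gamma_{i,n}\operatorname{vol}(L)$, where $\gamma_{i,n}>0$ depends only on $i$ and $n$.*
3. *For an affine variety $X$, the maximal number of nondegenerate critical points on $M$ of a function in $V_d(X)$ is $(\deg X)\,d^n+O(d^{n-1}\log d)$.*

Parts (1) and (2) answer the two questions recalled above.

The remark following Theorem 1 of [LS1] asserts growth of order $d^n$ for each $b_i$ with $i\le n-\operatorname{codim}W$. This needs an additional hypothesis.

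**Theorem D.**

1. *If $W$ is a real algebraic set of codimension $c$, with $1\le c\le n$, then $\gamma(W,\{i\})>0$ for $0\le i\le n-c$. On the sphere these Betti numbers can be made of order $d^n$ simultaneously.*
2. *For $n=k=2$ and $r=3$ there is a closed $W$ of codimension $1$ such that $b_1(\Sigma(p))=0$ for generic $p\in H_d^2$, for every $d\ge3$.*

We do not claim that $(r+2)^{-n}$ is optimal, or that $\beta(H_d)/(\nu_dd^n)$ converges for every $W$.

**Method.** As in [GW2, A1, LS1], we plant stable local models in small disjoint regions. Here this is done deterministically, in two ways. The first is substitution of Chebyshev polynomials, familiar from Chmutov's nodal hypersurfaces. The second is interpolation of jets, followed by a rescaling in the spirit of Viro's patchworking. The main ingredients are a model of degree $r+2$ for every $W$ (Proposition 5) and an interpolation scheme that uses every dimension of $V$ (Proposition 6).

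## 2. Models

For a map $f$ defined on an open subset of $\mathbb R^n$, write
$$\tau f(x)=(\partial^\alpha f_a(x))_{a\le k,\ |\alpha|\le r}\in J.$$
Thus $\Sigma(f)=(\tau f)^{-1}(W)$. Denote the corresponding coordinates on $J$ by $y_{a,\alpha}$. Fix a finite semialgebraic Whitney stratification of $J$ in which $W$ is a union of strata. A map to $J$ is *transverse* if it is transverse to every stratum.

We use three standard facts.

- Transversality to a Whitney stratification is a $C^1$-open condition on compact sets. A proper map that is submersive on each stratum is locally trivial, compatibly with the strata (Thom's first isotopy lemma). See [GM, Part I, Ch. 1].
- If $m\ge r$, then for almost every $q\in P_m^k$ both $\tau q$ and its restriction to a given hypersurface are transverse. This is parametric transversality.
- A subset of $\mathbb R^l$ defined by a Boolean combination of sign conditions on a bounded number of polynomials of degree at most $D$ has total Betti number $O(D^l)$. This is the Thom–Milnor bound for arbitrary formulae [GV].

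The last fact gives a constant $C=C(W)$ such that, for $q\in P_m^k$ and every round sphere $S\subset\mathbb R^n$,
$$b(\Sigma(q))\le C(m+1)^n,\qquad b(\Sigma(q)\cap S)\le C(m+1)^{n-1}.\tag{1}$$
For the second bound, use two stereographic charts and Mayer–Vietoris.

A **model of degree $m$** is a pair $(q,B)$, where $q\in P_m^k$ and $B\subset\mathbb R^n$ is a compact domain with smooth boundary, such that $\tau q|_B$ and $\tau q|_{\partial B}$ are transverse. Put
$$e_i(q,B)=b_i(\Sigma(q)\cap B)-b_i(\Sigma(q)\cap\partial B).$$

**Lemma 1.** *Each model has an open neighbourhood $\mathcal U(q,B)$ of $q$ in $C^\infty(B,\mathbb R^k)$ with the following property. Let $p:M\to\mathbb R^k$ be smooth. Let $(q_j,B_j)$ be finitely many models, and let $\varphi_j:B_j\to M$ be embeddings with disjoint images such that $p\circ\varphi_j\in\mathcal U(q_j,B_j)$. Then, for all $i$,*
$$b_i(\Sigma(p))\ge\sum_je_i(q_j,B_j).$$

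In this situation we say that $p$ **contains** these models. This is an open condition on $p$.

*Proof.* Choose $\mathcal U(q,B)$ convex and so small that both transversality conditions hold throughout it. For $g\in\mathcal U(q,B)$, apply the isotopy lemma to the segment from $q$ to $g$. It shows that the pair $(\Sigma(g)\cap B,\Sigma(g)\cap\partial B)$ is homeomorphic to the corresponding pair for $q$. Applied to a collar coordinate, the same lemma shows that $\Sigma(g)$ is a product near $\partial B$.

By invariance of $W$, we have $\Sigma(p\circ\varphi_j)=\varphi_j^{-1}\Sigma(p)$. Cover $\Sigma(p)$ by two open sets. The first, $U$, is its part in the interiors of the $\varphi_j(B_j)$. The second, $U'$, is its part outside slightly shrunken copies of these domains. Then
$$U\simeq\bigsqcup_j\Sigma(q_j)\cap B_j,\qquad U\cap U'\simeq\bigsqcup_j\Sigma(q_j)\cap\partial B_j.$$
Mayer–Vietoris gives $b_i(U)\le b_i(U\cap U')+b_i(\Sigma(p))$. ∎

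Let $E(m)$ be the supremum of $0$ and of the integers $\sum_{i\in I}e_i(q,B)$ over models of degree $m$.

**Lemma 2.** *There is a constant $C$ with $\beta(P_m)-C(m+1)^{n-1}\le E(m)\le\beta(P_m)$ for all $m$.*

*Proof.* The upper bound follows from Lemma 1, since $q$ contains $(q,B)$. For the lower bound we may assume $m\ge r$, after enlarging $C$. Choose $q$ with $\tau q$ transverse and $b_I(\Sigma(q))\ge\beta(P_m)$. Let $B_R$ be the closed ball of radius $R$ about $0$.

By semialgebraic triviality of $|x|^2$ [BCR, §9.3], $\Sigma(q)\cap B_R$ is a deformation retract of $\Sigma(q)$ for large $R$. By Sard's theorem, $(q,B_R)$ is a model for almost every $R$. Now apply (1). ∎

**Lemma 3.**

1. *If $(q,B)$ has degree $m\ge1$, some $g\in P_d^k$ contains $\lfloor d/m\rfloor^n$ copies of it.*
2. *If $g\in P_d^k$ contains a family of models, some $p\in H_d^k$ contains $\nu_d$ copies of that family.*

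*Proof.* (1) Put $l=\lfloor d/m\rfloor$; we may assume $l\ge 1$. Choose $R$ with $B\subset(-R,R)^n$. The Chebyshev polynomial $T_l$ maps $l$ disjoint open intervals diffeomorphically onto $(-1,1)$. Hence
$$\Phi(x)=R\,(T_l(x_1),\dots,T_l(x_n))$$
has $l^n$ inverse branches over $(-R,R)^n$, with disjoint images. Take $g=q\circ\Phi$.

(2) Put
$$p_\varepsilon(x_0,x')=x_0^d\,g\!\left(\frac{x'}{\varepsilon x_0}\right),\qquad\psi_\varepsilon(u)=\frac{(1,\varepsilon u)}{\sqrt{1+\varepsilon^2|u|^2}}.$$
Then $p_\varepsilon\in H_d^k$, and $\psi_\varepsilon$ parametrizes the upper hemisphere. As $\varepsilon\to0$,
$$p_\varepsilon\circ\psi_\varepsilon=(1+\varepsilon^2|u|^2)^{-d/2}g\longrightarrow g$$
smoothly on compact sets. For even $d$ the same holds on the lower hemisphere, with $-\psi_\varepsilon$. ∎

## 3. A model of degree $r+2$

We use twice the following classical fact.

**(S)** *If $\sigma\ne0$ is a real form of degree $s$, the operator $\sigma(\partial)$ maps the forms of degree $j+s$ onto the forms of degree $j$.*

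Indeed, for the inner product $\langle f,g\rangle=(f(\partial)g)(0)$, its adjoint is multiplication by $\sigma$, which is injective.

**Lemma 4.** *Let $S\subset J$ be a nonempty submanifold of codimension $c\le n$. There is $f_0\in P_{r+1}^k$ such that $\tau f_0(0)\in S$ and $\tau f_0$ is transverse to $S$ at $0$.*

*Proof.* Let $P=P_{2r+1}^k$ and $A=\dim P$. Elements of $P$ realize arbitrary $r$-jets at any two distinct points. Therefore
$$Y_1=\{(x,f):\tau f(x)\in S\},\qquad Y_2=\{(x,x',f):x\ne x',\ \tau f(x),\tau f(x')\in S\}$$
are nonempty manifolds of dimensions $A+n-c$ and $A+2(n-c)$.

Let $A'$ be the maximal rank of the projection $Y_1\to P$. Near a point of maximal rank, its fibres have dimension $e=A+n-c-A'$. Suppose $A'<A$, so that $e>n-c\ge0$. By the constant rank theorem, nearby pairs of distinct points in a common fibre form a manifold of dimension
$$A'+2e=A+n-c+e>\dim Y_2.$$
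This manifold embeds in $Y_2$, a contradiction.

So the projection is a submersion at some $(x,f)$. This means that $\tau f$ is transverse to $S$ at $x$. Translate $x$ to $0$ and discard the terms of degree greater than $r+1$. ∎

**Proposition 5.** *If $1\le\operatorname{codim}W\le n$, there is a model $(q,B)$ of degree $r+2$ such that $\Sigma(q)$ meets $B$ and misses $\partial B$. In particular $e_0(q,B)\ge1$.*

*Proof.* Let $W'$ be the union of the strata of $W$ of codimension at most $n$. It is nonempty and has positive codimension. Choose a nonzero polynomial $F$ on $J$ of least degree that vanishes on $W'$. It is not constant.

Let $s\le r$ be the largest order $|\alpha|$ of a variable occurring in $F$, and let $y_{a,\alpha_0}$ be such a variable. By minimality of the degree, $\partial F/\partial y_{a,\alpha_0}$ does not vanish identically on $W'$. So it is nowhere zero on some nonempty open subset $S$ of a stratum of $W'$.

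Take $f_0$ from Lemma 4 and put $y_0=\tau f_0(0)$. The form
$$\sigma(\xi)=\sum_{|\alpha|=s}\frac{\partial F}{\partial y_{a,\alpha}}(y_0)\,\xi^\alpha$$
is nonzero. Choose $j\ge1$ with $s+2j\in\{r+1,r+2\}$. By (S), there is a form $Q$ of degree $s+2j$ with $\sigma(\partial)Q=|x|^{2j}$. With $\mathbf e_a$ the $a$-th basis vector of $\mathbb R^k$, set
$$f_\varepsilon(x)=f_0(x)+\varepsilon^{s+1}Q(x/\varepsilon)\,\mathbf e_a\in P_{r+2}^k.$$
Since $\deg Q>r$, we still have $\tau f_\varepsilon(0)=y_0$.

At $x=\varepsilon u$, the added term changes $y_{a,\alpha}$ by $\varepsilon^{s+1-|\alpha|}\partial^\alpha Q(u)$. The polynomial $F$ involves only variables with $|\alpha|\le s$, and $F(y_0)=0$. Hence, uniformly for $u$ in compact sets,
$$F(\tau f_\varepsilon(\varepsilon u))=\varepsilon\big(\ell(u)+|u|^{2j}\big)+O(\varepsilon^2),$$
where $\ell$ is the differential of $F\circ\tau f_0$ at $0$. Fix $R$ with $\ell(u)+|u|^{2j}>0$ on $|u|=R$. Then fix $\varepsilon>0$ so small that $F\circ\tau f_\varepsilon>0$ on the boundary of $B=B_{\varepsilon R}$.

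Among maps with $r$-jet $y_0$ at $0$, transversality to $S$ at $0$ is a Zariski open condition on the terms of degree $r+1$. It is nonempty, since $f_0$ satisfies it. So an arbitrarily small change of those terms makes $\tau f_\varepsilon$ transverse to $S$ at $0$.

Every $q\in P_{r+2}^k$ near the resulting map satisfies $\tau q(B)\cap S\ne\emptyset$ and $F\circ\tau q>0$ on $\partial B$. Choose such a $q$ for which $(q,B)$ is a model. Then $\tau q(\partial B)$ misses $W'$ because $F>0$ there. It misses the other strata of $W$ by transversality, since their codimension exceeds $n$. ∎

**Proof of Theorem A.** Combine Proposition 5 with Lemmas 3 and 1. ∎

**Proof of Theorem B(1), (2).** By (1), $\gamma:=\limsup\beta(P_m)/m^n$ is finite. By Lemma 2 it equals $\limsup E(m)/m^n$. Lemmas 3 and 1 give
$$\liminf_{d\to\infty}\frac{\beta(P_d)}{d^n}\ge\frac{E(m)}{m^n}\qquad\text{for every }m\ge1.$$
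So the limit exists, and
$$\gamma=\lim_{m\to\infty}\frac{E(m)}{m^n}=\sup_{m\ge1}\frac{E(m)}{m^n}.\tag{2}$$
Under the extra hypotheses of part (1), Proposition 5 gives $E(r+2)\ge1$. Finally, Lemma 3(2) gives $\beta(H_d)\ge\nu_dE(d)$. ∎

## 4. Transfer to arbitrary varieties

Let $V$ be a space of smooth functions on $M$, of finite dimension $D\ge1$. Let $\Omega\subset M$ be a coordinate domain, identified with an open subset of $\mathbb R^n$. Assume that **no nonzero element of $V$ has zero $\kappa$-jet at a point of $\Omega$**, and put
$$K=\binom{\kappa+n-1}{n-1}.$$

For bounded multiplicities and high powers of an ample bundle, Alexander and Hirschowitz [AH] proved a maximal rank theorem for interpolation of jets. The next statement is elementary, because we are free to choose the multiplicities. It allows them to be large and needs no ampleness.

**Proposition 6.** *There are distinct points $z_1,\dots,z_h\in\Omega$ and integers $m_j\ge0$ such that taking the Taylor polynomial of order $m_j$ at each $z_j$ gives an isomorphism*
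$$V\longrightarrow\bigoplus_{j=1}^hP_{m_j},$$
*and the numbers $D_j=\sum_{l\ge j}\dim P_{m_l}$ satisfy $D_j\le(m_j+1)K$.*

*Proof.* We first show that a subspace $V'\subset V$ with $\dim V'>mK$ realizes all $m$-jets at some point of $\Omega$.

Suppose it does not. On a nonempty open set, the $m$-jet map of $V'$ has constant rank and is not onto. On a smaller open set there are then smooth functions $a_\alpha$, not all zero, with
$$\sum_{|\alpha|\le m}a_\alpha\,\partial^\alpha f=0\qquad\text{for all }f\in V'.$$
(This is a *Laplace equation* in the sense of classical projective geometry.) Let $s\le m$ be the order of this equation. Choose $z$ where $\sigma(\xi)=\sum_{|\alpha|=s}a_\alpha(z)\xi^\alpha$ is nonzero.

For $0\ne f\in V'$, let $f_*$ be the lowest nonzero homogeneous term of its Taylor series at $z$. By assumption $\deg f_*\le\kappa$. The lowest-order term of the equation gives $\sigma(\partial)f_*=0$. Filtering $V'$ by order of vanishing at $z$ and using (S), we get
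$$\dim V'\le\dim\ker\big(\sigma(\partial)|_{P_\kappa}\big)=\dim P_\kappa-\dim P_{\kappa-s}\le sK\le mK,$$
where $P_l=0$ for $l<0$. This is a contradiction.

Now start with $V^{(1)}=V$. Given $V^{(j)}$ of dimension $D_j>0$, put $m_j=\lceil D_j/K\rceil-1$, so that
$$m_jK<D_j\le(m_j+1)K.$$
Choose $z_j$ where the Taylor map $V^{(j)}\to P_{m_j}$ is onto, and let $V^{(j+1)}$ be its kernel. The process ends with the zero space. The total Taylor map is therefore injective between spaces of equal dimension. The points are distinct because all elements of $V^{(j)}$ vanish at $z_1,\dots,z_{j-1}$. ∎

**Proposition 7.** *With these integers $m_j$, we have $\beta(V)\ge\sum_jE(m_j)$. Consequently:*

1. *If $0<\eta<n!\,\gamma$, there is $m_*$, independent of $V$, such that*
$$\beta(V)\ge(n!\,\gamma-\eta)(D-m_*K).$$
2. *If $\beta(P_m)\ge am^n-O(m^{n-1})$, there is $C$, independent of $V$, such that*
$$\beta(V)\ge n!\,aD-CK(1+\log D).$$

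*Proof.* If $E(m_j)>0$, choose a model $(q_j,B_j)$ of degree $m_j$ attaining it. Otherwise put $q_j=0$ and use no model at $z_j$.

For small $\varepsilon>0$ put $\varepsilon_j=\varepsilon^{1/(m_j+1/2)}$. Let $p_\varepsilon\in V^k$ be the element whose Taylor polynomial of order $m_j$ at $z_j$ is $q_j((x-z_j)/\varepsilon_j)$, for each $j$. All prescribed coefficients are $O(\varepsilon^{-1})$, so $p_\varepsilon=O(\varepsilon^{-1})$ in the fixed finite-dimensional space $V^k$. Taylor's theorem gives, in every $C^l$ norm on every compact set,
$$p_\varepsilon(z_j+\varepsilon_ju)-q_j(u)=O(\varepsilon^{-1}\varepsilon_j^{m_j+1})=O(\varepsilon_j^{1/2}).$$
For small $\varepsilon$ the domains $z_j+\varepsilon_jB_j$ are disjoint and lie in $\Omega$. Thus $p_\varepsilon$ contains all the chosen models, and Lemma 1 applies.

(1) By (2), there is $m_*$ with $E(m)\ge(n!\,\gamma-\eta)\dim P_m$ for $m\ge m_*$. If $j$ is the first index with $m_j<m_*$, then $D_j\le m_*K$. So the indices with $m_j\ge m_*$ account for at least $D-m_*K$ dimensions.

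(2) By Lemma 2, there is $C$ with $E(m)\ge\big(n!\,a-\frac C{m+1}\big)\dim P_m$ for all $m\ge0$. With $D_{h+1}=0$, we have
$$\sum_j\frac{\dim P_{m_j}}{m_j+1}\le K\sum_j\frac{D_j-D_{j+1}}{D_j}\le K\sum_{l=1}^D\frac1l\le K(1+\log D).\qquad∎$$

For zero sets, that is, $r=0$ and $W=\{0\}$, Proposition 7 also holds when $V$ is a space of sections of a real line bundle. One trivializes the bundle over $\Omega$, and the proofs are unchanged.

**Proof of Theorem B(3).** We may assume $\gamma>0$. Put $\delta=\deg X$. Every nonempty open subset of $M$ is Zariski dense in $X$, so the Hilbert polynomial gives
$$D=\dim V_d(X)=\delta d^n/n!+O(d^{n-1}).$$
A nonzero element of $V_d(X)$, homogenized to degree $d$, cuts out a divisor of degree $\delta d$ on the projective closure of $X$. Its order of vanishing at a smooth point is the multiplicity of this divisor there, hence at most $\delta d$. So we may take $\kappa=\delta d$, and $K=O(d^{n-1})$. Apply Proposition 7(1) and let $\eta\to0$. ∎

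## 5. Sharp asymptotics

We use the theorem of Itenberg and Viro [IV], whose proof is also reproduced in [Be]:

*For fixed $e\ge1$ and all large $d$, there is a nonsingular hypersurface $Y\subset\mathbb{RP}^e$ of degree $d$ with $b(Y)\ge d^e-O(d^{e-1})$.*

Asymptotically maximal complete intersections in projective space are also due to Itenberg and Viro; see [Be]. We need an affine version with an error term. We deduce it from the hypersurface case by a degeneration of the kind used by Sturmfels [St].

**Lemma 8.** *For zero sets of $k\le n$ functions and the total Betti number,*
$$\beta(P_d)\ge\binom{n-1}{k-1}d^n-O(d^{n-1}).$$

*Proof.* For a manifold $Y$ without boundary, let $\rho(Y)\le b(Y)$ be the rank of the mod 2 intersection form on $H_*(Y)$. This rank is additive under disjoint unions and multiplicative under products. It does not increase on passing to an open subset. If finite, it is attained on a relatively compact open subset.

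For a smooth map $g:U\to\mathbb R^l$, let $\rho(g)$ be this rank for the manifold of regular zeros of $g$. The implicit function theorem gives:

**(R)** If $\rho(g)<\infty$, there is a relatively compact open $U'\subset U$ such that $\rho(g'|_{U'})\ge\rho(g)$ whenever $g'$ is sufficiently $C^1$-close to $g$ on $\overline{U'}$.

For a form $G$, let $\rho_+(G)$ denote $\rho$ of the function $G(1,\cdot)$ on the open positive orthant.

*Step 1: hypersurfaces in an orthant.* Take $Y\subset\mathbb{RP}^e$ as above, and a transverse hyperplane section $Y_\infty$. The intersection form of $Y$ is nondegenerate. By the Thom isomorphism, the image of $H_*(Y\setminus Y_\infty)$ in $H_*(Y)$ has codimension at most $b(Y_\infty)=O(d^{e-1})$. Hence
$$\rho(Y\setminus Y_\infty)\ge b(Y)-2b(Y_\infty).$$
An affine translation moves any compact set into the positive orthant. Using degree $d-e-1$ in place of $d$, we obtain forms $G_e$ of degree $d-e-1$ in $e+1$ variables with $\rho_+(G_e)\ge d^e-O(d^{e-1})$.

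*Step 2: one form with large restrictions.* Put
$$F=\sum_{0\le a<b\le n}\lambda^{b-a}\,x_ax_{a+1}\cdots x_b\;G_{b-a}(x_a,\dots,x_b).$$
Let $F_{a,b}$ be obtained from $F$ by setting all variables except $x_a,\dots,x_b$ to zero. As $\lambda\to\infty$, the form $\lambda^{a-b}F_{a,b}$ tends to $x_a\cdots x_b\,G_{b-a}$. By (R) we can fix $\lambda$ with $\rho_+(F_{a,b})\ge\rho_+(G_{b-a})$ for all $a<b$.

*Step 3: intersecting translates.* For small $t>0$ define $f=(f_1,\dots,f_k)\in P_d^k$ by
$$f_j(x_1,\dots,x_n)=F(1,t^{-j}x_1,t^{-2j}x_2,\dots,t^{-nj}x_n).$$
Fix a sequence $0=i_0<i_1<\dots<i_k=n$. With $x_0=1$, introduce coordinates $v$ on the positive orthant by
$$x_l/x_{l-1}=t^{\mu}v_l\qquad\text{for }i_{\mu-1}<l\le i_\mu.$$
The arguments $w_l=t^{-lj}x_l$ of $F$ in $f_j$ satisfy $w_l/w_{l-1}=t^{\mu-j}v_l$. Put $a=i_{j-1}$ and $b=i_j$. As $t\to0$, we have $w_l/w_a\to0$ for $l\notin[a,b]$. Therefore
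$$f_j/w_a^d\longrightarrow F_{a,b}(1,\,v_{a+1},\,v_{a+1}v_{a+2},\,\dots,\,v_{a+1}\cdots v_b)$$
smoothly on compact sets.

These $k$ limits involve disjoint sets of variables, so their manifold of common regular zeros is a product. By (R), a fixed relatively compact set in the coordinates $v$ contributes at least
$$\prod_j\rho_+(F_{i_{j-1},i_j})\ge d^n-O(d^{n-1})$$
to $\rho(f)$.

There are $\binom{n-1}{k-1}$ sequences. For small $t$ the corresponding regions are disjoint, since two different sequences give different powers of $t$ to some ratio $x_l/x_{l-1}$. So $\rho(f)\ge\binom{n-1}{k-1}d^n-O(d^{n-1})$.

By (R) this bound persists near $f$. The maps having a nonregular zero form a semialgebraic set of measure zero, which is nowhere dense. Outside this set, the total Betti number of the zero set is at least $\rho$. ∎

**Proof of Theorem C.** In (1) and (2), let $V$ be the space of real sections of $L^{\otimes d}$. If $A$ is very ample, a divisor in $|dL|$ has multiplicity at most $d\,(L\cdot A^{n-1})$ at each point. So we may take $K=O(d^{n-1})$.

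(1) Riemann–Roch and Serre vanishing give $D=(L^n)d^n/n!+O(d^{n-1})$. By Lemma 8 and Proposition 7(2), on a nonempty open subset of $V^k$ the common zero set $Z$ satisfies
$$b(Z(\mathbb R))\ge\binom{n-1}{k-1}(L^n)d^n-O(d^{n-1}\log d).$$
By Bertini's theorem, for large $d$ this open set contains a tuple defining a smooth complete intersection $Z_d$. The Lefschetz hyperplane theorem and adjunction give
$$b(Z_d(\mathbb C))=\binom{n-1}{k-1}(L^n)d^n+O(d^{n-1});$$
see [A2, Proposition 2.2]. The Smith–Thom inequality supplies the upper bound.

(2) Let $\gamma_{i,n}=\gamma(\{0\},\{i\})$ for $r=0$ and $k=1$. It is positive by Theorem D(1), proved below. Apply Proposition 7(1) along a sequence of degrees for which $n!\,D/d^n\to\operatorname{vol}(L)$.

(3) Take $r=k=1$, $W=\{df=0\}$ and $I=\{0\}$. The polynomial $\sum_iT_m(x_i)$ has $(m-1)^n$ nondegenerate critical points, so $\beta(P_m)\ge(m-1)^n$. Put $\delta=\deg X$. Proposition 7(2), with $D$ and $K$ as in the proof of Theorem B(3), gives
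$$\beta(V_d(X))\ge\delta d^n-O(d^{n-1}\log d).$$
Morse functions are dense in $V_d(X)$, as one sees by adding a generic linear function. This proves the lower bound.

For the upper bound, fix finitely many generators of the module of derivations of the real coordinate ring of $X$. They span the tangent space at every point of $M$, and their coefficients have degree at most some $c_0$. A function $p\in V_d(X)$ has finitely many nondegenerate critical points. Choose $n$ real linear combinations $\xi_1,\dots,\xi_n$ of the generators that are independent at each of these points. The points are then isolated solutions on $X$ of $\xi_1p=\dots=\xi_np=0$. By Bézout's inequality there are at most $\delta(d+c_0)^n$ of them. ∎

## 6. Individual Betti numbers

**Proof of Theorem D(1).** Put $t=n-c$. By Lemmas 1 and 3, it suffices to find one model with $e_i\ge1$ for all $0\le i\le t$. For $t=0$ use Proposition 5. Assume $t\ge1$.

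Apply Lemma 4 to the invariant set of points near which $W$ is a submanifold of codimension $c$. After restricting and changing coordinates, we get a smooth map $f_0$ on $\mathbb R^t\times\mathbb R^c$ with $\Sigma(f_0)=\mathbb R^t\times\{0\}$, cut out transversally.

Choose a closed connected hypersurface $T\subset\mathbb R^t\times(0,\infty)$ with $b_i(T)\ge1$ for $0\le i\le t$. For example, take the connected sum of $S^t$ and the products $S^i\times S^{t-i}$ with $0<i<t$. Arrange that $T$ contains a flat disc $\Delta\times\{1\}$. Choose a tubular neighbourhood
$$\psi=(\psi',\psi''):T\times(1-\eta,1+\eta)\to\mathbb R^t\times(0,\infty)$$
with $\psi((u,1),\theta)=(u,\theta)$ for $u\in\Delta$.

Let $\mathbb D^c$ be the closed unit disc. Embed $B=T\times\mathbb D^c$ in $\mathbb R^n$ as a tubular neighbourhood of $T\subset\mathbb R^{t+1}\subset\mathbb R^n$. Near $\partial B$ define
$$\varphi(z,v)=\Big(\psi'(z,|v|),\ \psi''(z,|v|)\frac v{|v|}\Big).$$
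This is a local diffeomorphism whose image misses $\mathbb R^t\times\{0\}$. Over $\Delta$ it is $((u,1),v)\mapsto(u,v)$, and we extend it by this formula to $\Delta\times\mathbb D^c$.

Choose a smooth $g:B\to\mathbb R^k$ equal to $f_0\circ\varphi$ near $\partial B$ and over a smaller disc $\Delta'\subset\Delta$. By invariance of $W$, the set $\Sigma(g)$ misses $\partial B$. Over $\Delta'$ it is the zero section, cut out transversally.

Approximate $g$ in $C^{r+1}(B)$ by a polynomial map $q$ with $\tau q$ transverse on $\mathbb R^n$ and on $\partial B$. Since $W$ is closed, for a close enough approximation $Y=\Sigma(q)\cap B$ misses $\partial B$. Moreover, the projection $\pi:Y\to T$ is a homeomorphism over a still smaller disc.

Thus $Y$ is a compact union of components of the $t$-dimensional real algebraic set $\Sigma(q)$. It therefore has a mod 2 fundamental class $[Y]$, by the theorem of Borel and Haefliger [BCR, Ch. 11]. Computing the degree over the small disc gives $\pi_*[Y]=[T]$.

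If $0\ne\omega\in H^i(T)$, Poincaré duality gives $\omega'$ with $\langle\omega\omega',[T]\rangle=1$. Then $\langle\pi^*\omega\,\pi^*\omega',[Y]\rangle=1$, so $\pi^*\omega\ne0$. Hence $e_i(q,B)=b_i(Y)\ge b_i(T)\ge1$. ∎

**Proof of Theorem D(2).** At a fold point of a map to the $(x,y)$-plane, the image of the singular curve is a smooth curve germ. Its 2-jet is determined by the 3-jet of the map. Let $W_1$ be the set of fold 3-jets for which this image is a graph $y=h(x)$ with $|h'|\le1$ and $h''\ge0$ at the point. Let $W$ be the closure of $W_1$.

Then $W$ is closed, semialgebraic and invariant. It lies in the hypersurface $\{\det df=0\}$. It has nonempty interior in that hypersurface, as the germ $(u,v)\mapsto(u,u^2+v^2)$ shows, so it has codimension $1$. The fold jets in $W$ are exactly those in $W_1$.

For $d\ge3$, the space $H_d$ realizes all 3-jets at every point. By parametric transversality and Whitney's theorem, a generic $p\in H_d^2$ has only folds and cusps. Its singular set is a disjoint union of circles, and $\Sigma(p)$ is a closed semialgebraic subset of it.

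Suppose $\Sigma(p)$ contains one of these circles. Take a point of the circle where $x\circ p$ is maximal. It is not a fold point, since the image would have a vertical tangent there. So it is a cusp, and along the circle
$$p(\theta)=p(0)+\mathbf a\,\theta^2+\mathbf b\,\theta^3+O(\theta^4),\qquad\det(\mathbf a,\mathbf b)\ne0.$$
The bound $|h'|\le1$ at nearby folds forces the first coordinate $a_1$ of $\mathbf a$ to be nonzero. But then
$$h''=\frac{\dot x\ddot y-\ddot x\dot y}{\dot x^3}=\frac{3\det(\mathbf a,\mathbf b)}{4a_1^3\,\theta}+O(1),$$
which is negative on one side of the cusp. This contradicts $h''\ge0$. So $\Sigma(p)$ contains no circle, and $b_1(\Sigma(p))=0$. ∎
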